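\documentclass{amsart}
\usepackage[all,cmtip]{xy}
\usepackage{mathtools, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\setenumerate{label={\normalfont(\alph*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bJ}{\mathbf{J}}

\begin{document}

\title{A homotopy decomposition of the double loop space of the mod-$p$ Moore space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every odd prime $p$ and every $n\ge 1$, the loop space of Anick's space $T^{2n+1}(p)$ is a retract of $\Omega^2P^{2n+1}(p)$. This proves a conjecture of Cohen, Moore and Neisendorfer whose analogue for mod-$p^r$ Moore spaces with $r\ge 2$ is a theorem of Neisendorfer, and it splits the homotopy groups of Anick's space off those of the Moore space. The decomposition is obtained by lifting looped Hopf invariants of the fibre of the pinch map to fibres of degree $p^2$ maps on spheres. We construct the lifts by an obstruction theory based on orthogonal calculus.
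\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and localize at $p$. Write $P^m(p^r)$ for the Moore space $S^{m-1}\cup_{p^r}e^m$ and $S^m\{k\}$ for the homotopy fibre of the degree $k$ map on $S^m$. The pinch map onto the top cell determines a homotopy fibration sequence
\[
\Omega S^{2n+1}\xrightarrow{\ \partial\ } F\longrightarrow P^{2n+1}(p^r)\longrightarrow S^{2n+1}.
\]
In \cite{CMN1} and \cite{N3}, Cohen, Moore and Neisendorfer showed that
\begin{equation}\label{CMNdecomp}
\Omega F\simeq S^{2n-1}\times\prod_{k\ge 1}S^{2np^k-1}\{p^{r+1}\}\times\Omega Q,
\end{equation}
where $Q$ is a wedge of mod-$p^r$ Moore spaces. The first component $\pi:\Omega^2S^{2n+1}\to S^{2n-1}$ of $\Omega\partial$ is the map with which they determined the odd primary homotopy exponents of spheres \cite{CMN2}. Anick \cite{An} for $p\ge5$, and Gray and Theriault \cite{GT} for all odd $p$, later realized such a map as the connecting map of a homotopy fibration
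\[
S^{2n-1}\longrightarrow T^{2n+1}(p^r)\longrightarrow\Omega S^{2n+1}.
\]

Since $\Omega^2P^{2n+1}(p^r)$ is the fibre of $\Omega\partial$, its homotopy type depends on the other components as well. Cohen, Moore and Neisendorfer conjectured that the fibre of $\pi$, now known as $\Omega T^{2n+1}(p^r)$, is a retract of $\Omega^2P^{2n+1}(p^r)$ (see \cite{CMN3} and \cite{TW}). For $r\ge 2$, Neisendorfer gave two proofs \cite{N99, N00}, and Theriault gave another for $p\ge5$ \cite{T}. The case $r=1$, which is the one responsible for the exponent theorem, has remained open. Gray \cite{Gfilter} studied the components of $\Omega\partial$ by means of Hopf invariants defined on $F$, and Theriault and Wu \cite{TW} proved an approximation to the conjecture for $p\ge 5$. A refinement of the conjecture, which asks for additional multiplicative structure and which we do not address, is among the hypotheses in Devalapurkar's construction of $BP\langle n\rangle$ as a Thom spectrum \cite{D}. In this paper we prove the conjecture for $r=1$.

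\begin{theorem}\label{mainthm}
For every odd prime $p$ and every $n\ge1$, there is a $p$-local homotopy equivalence
\[
\Omega^2P^{2n+1}(p)\simeq\Omega T^{2n+1}(p)\times\prod_{k\ge1}\Omega S^{2np^k-1}\{p^2\}\times\Omega^2Q .
\]
\end{theorem}

On homotopy groups this gives the following splitting.

\begin{corollary}\label{groups}
$\pi_m(P^{2n+1}(p))\cong\pi_{m-1}(T^{2n+1}(p))\oplus\bigoplus_{k\ge1}\pi_{m-1}(S^{2np^k-1}\{p^2\})\oplus\pi_m(Q)$ for all $m\ge3$.
\end{corollary}

We deduce Theorem \ref{mainthm} from a complete description of $\Omega\partial$.

\begin{theorem}\label{boundary}
For $r=1$, the equivalence \eqref{CMNdecomp} can be chosen so that the first component of $\Omega\partial$ is the connecting map of Anick's fibration and all other components are nullhomotopic.
\end{theorem}

The strategy resembles that of Amelotte's decomposition of $\Omega^3S^{17}\{2\}$ \cite{Am}. There, a nullhomotopy of Richter \cite{Ri}, which takes place in the sphere $S^{4n-1}$ itself and not merely in $\Omega^2S^{4n+1}$, selects a well-behaved lift of the looped James--Hopf invariant to the fibre of a power map. A calculation with primitive homology classes then turns the lift into a splitting. We do the same for the Hopf invariants of $F$. The generator of $H^{2np^k}(F)$ is the Euler class of a spherical fibration, whose connecting map $\Omega F\to S^{2np^k-1}$ serves as a looped Hopf invariant with values in a sphere. Since $p^2$ times this Euler class is a cup product, we can nullhomotope $p^2$ times the connecting map and obtain a lift to $S^{2np^k-1}\{p^2\}$. On $\Omega S^{2n+1}$ the Euler class is already a cup product, and this will force the lift to vanish on $\Omega^2S^{2n+1}$.

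To make this argument work we need to pass from cohomology classes to spherical fibrations. We do so by requiring all constructions to be natural in an auxiliary vector space. Weiss' orthogonal calculus \cite{W} and Arone and Mahowald's calculation of the Goodwillie tower of a sphere \cite{AM} then show that nearly all obstruction groups vanish. Calculus has been applied to the suspension maps of spheres before, in \cite{Ar}, \cite{B} and \cite{Ne}. The remaining obstructions are handled in part by the divisibility of the attaching maps of $F$, an idea we take from Gray and Theriault \cite{GT}. In section 2 we derive the theorems from the existence of the lifts (Proposition \ref{lifts}). Section 3 sets up the obstruction theory, and the lifts are constructed in section 4.

\section{The decomposition of $\Omega^2P^{2n+1}(p)$}

From now on $r=1$, and (co)homology has mod-$p$ coefficients unless others are indicated. Abbreviate $P=P^{2n+1}(p)$ and $T=T^{2n+1}(p)$, and set
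\[
\Pi=\prod_{k\ge1}S^{2np^k-1}\{p^2\},\qquad X=S^{2n-1}\times\Pi .
\]
We call $S^{2n-1}$ the $0^{th}$ factor of $X$. The reduced integral cohomology of $F$ has one generator $e_j$ in each degree $2nj$, and $\partial^\ast e_j=p\gamma_j$, where the $\gamma_j$ are the divided power generators of $H^\ast(\Omega S^{2n+1};\Z)$. Consequently
\begin{equation}\label{cup}
e_ie_j=p\binom{i+j}{i}e_{i+j}.
\end{equation}
We begin by recalling the two known results that we need.

\begin{theorem}[\cite{CMN1}, \cite{N3}, \cite{CMN4}]\label{CMN}
There are a simply-connected wedge $Q$ of mod-$p$ Moore spaces and maps $\omega:Q\to F$ and $\iota:X\to\Omega F$ such that:
\begin{enumerate}
\item the product $\iota\cdot\Omega\omega:X\times\Omega Q\to\Omega F$ is a homotopy equivalence;
\item for each $k\ge0$, $\iota_\ast$ sends the generator of degree $2np^k-1$ in the homology of the $k^{th}$ factor to a class whose homology suspension generates $H_{2np^k}(F)$;
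\item the composite $\Omega Q\xrightarrow{\Omega\omega}\Omega F\to\Omega P$ has a left homotopy inverse.
\end{enumerate}
\end{theorem}

The class in (b) is $\mathrm{ad}^{p^k-1}(v)(u)\in H_\ast(\Omega F)\subset H_\ast(\Omega P)=T(u,v)$.

\begin{theorem}[{\cite[Section 3]{GT}}]\label{GT}
There is a homotopy fibration $S^{2n-1}\to R_0\to F$ whose connecting map $\rho_0:\Omega F\to S^{2n-1}$ is an isomorphism on $H_{2n-1}(\;)$ and whose pullback along $\partial$ is Anick's fibration. In particular, there is a homotopy fibration $T\to R_0\to P$.
\end{theorem}

The new ingredient is the following proposition, which is proved in section 4.

\begin{proposition}\label{lifts}
For each $k\ge1$ there is a map $\rho_k:\Omega F\to S^{2np^k-1}\{p^2\}$ such that:
\begin{enumerate}
\item the composite $\Omega F\xrightarrow{\rho_k}S^{2np^k-1}\{p^2\}\to S^{2np^k-1}$ pulls a generator of $H^{2np^k-1}(S^{2np^k-1})$ back to the cohomology suspension of $e_{p^k}$;
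\item $\rho_k\circ\Omega\partial$ is nullhomotopic.
\end{enumerate}
\end{proposition}

To assemble these maps we use a standard criterion.

\begin{lemma}\label{atomic}
Let $f$ be a self-map of $X$, and let $f_k$ be the self-map of the $k^{th}$ factor obtained by including, applying $f$ and projecting. If $f_k$ is nonzero in $H^{2np^k-1}(\;)$ for every $k\ge0$, then $f$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $k\ge1$. The cohomology of $S^{2np^k-1}\{p^2\}$ has a basis consisting of classes $y_i$ of degree $(2np^k-2)i$ and classes $xy_i$, where $i\ge0$ and $|x|=2np^k-1$. The first Bockstein vanishes, and the second sends $y_i$ to a nonzero multiple of $xy_{i-1}$. Since $f_k^\ast x\neq0$, induction on $i$ shows that $f_k^\ast$ is an isomorphism. The same is clear for $f_0^\ast$.

The primitives of $H_\ast(X)$ have a basis of classes coming from the individual factors. Their degrees are $2np^k-1$ for $k\ge0$, and $2p^i(np^k-1)$ for $k\ge1$ and $i\ge0$. These numbers are distinct and $f_\ast$ is nonzero on each of the classes, so $f_\ast$ is injective on primitives and hence injective. As $X$ is a simple space of finite type, $f$ is an equivalence.
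\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Let $\rho=(\rho_0,\rho_1,\dots):\Omega F\to X$. By Theorem \ref{CMN}(b), Theorem \ref{GT} and Proposition \ref{lifts}(a), the composite $\rho\circ\iota$ satisfies the hypothesis of Lemma \ref{atomic}, so it is an equivalence. By Theorem \ref{CMN}(c), $\Omega\omega$ has a left homotopy inverse $\rho_\infty:\Omega F\to\Omega Q$ which factors through $\Omega P$. Thus $\rho_\infty\circ\Omega\partial$ is nullhomotopic, and it remains to show that $(\rho,\rho_\infty):\Omega F\to X\times\Omega Q$ is an equivalence.

Let $\iota':X'\to\Omega F$ be the fibre of $\rho_\infty$, and let $\mathrm{pr}:\Omega F\to X$ be the projection given by Theorem \ref{CMN}(a). On homotopy groups, the image of $\iota'$ is a complement to the image of $\Omega\omega$. Hence $\mathrm{pr}\circ\iota'$ is an equivalence, and we use it to identify $X'$ with $X$. The first Bockstein is zero on $H_\ast(X)$ and is acyclic on $\widetilde H_\ast(\Omega Q)$, so $\mathrm{pr}$ induces an isomorphism $E^2(\Omega F)\to E^2(X)=H_\ast(X)$ of second pages of Bockstein spectral sequences. It follows that $\iota$ and $\iota'$ induce the same map on $E^2$, so $(\rho\circ\iota')_\ast=(\rho\circ\iota)_\ast$. Therefore $\rho$ restricts to an equivalence on the fibre of $\rho_\infty$, as required.
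\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\Omega R_0$ is the fibre of $\rho_0$, the composite $\Omega R_0\to\Omega F\to\Pi\times\Omega Q$ of the fibre inclusion with $(\rho_1,\rho_2,\dots,\rho_\infty)$ is an equivalence. The homotopy commutative diagram
\[
\xymatrix{
\Omega T\ar[r]\ar[d] & \Omega R_0\ar[d]\ar[dr]^{\simeq} \\
\Omega^2S^{2n+1}\ar[r]^-{\Omega\partial} & \Omega F\ar[r] & \Pi\times\Omega Q
}
\]
has nullhomotopic bottom row, so $\Omega T\to\Omega R_0$ is nullhomotopic. Its homotopy fibre is $\Omega^2P$, and therefore $\Omega^2P\simeq\Omega T\times\Omega^2R_0\simeq\Omega T\times\Omega\Pi\times\Omega^2Q$.
\end{proof}

Corollary \ref{groups} follows by taking homotopy groups. We also obtain a splitting of the bottom Moore space off $\Omega T$ after only two suspensions.

\begin{corollary}
For $n\ge2$, $P^{2n+1}(p)$ is a retract of $\Sigma^2\Omega T^{2n+1}(p)$.
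\end{corollary}

\begin{proof}
The split inclusion $\Omega T\to\Omega^2P$ is an isomorphism on $\pi_{2n-2}(\;)\cong\Zp$. Precomposing its double adjoint $\Sigma^2\Omega T\to P$ with the inclusion of the bottom Moore space gives a self-map of $P$ which is an isomorphism on $\pi_{2n}(\;)$, hence an equivalence.
\end{proof}

\section{Spherical fibrations and orthogonal calculus}

Fix $k\ge1$ and an integer $t\ge p^{k+1}$, which will eventually tend to infinity. Set
\[
d=p^k,\qquad N=nd,\qquad a=2t+1,\qquad c=2(a+1)d .
\]
Throughout, $q$ stands for $p^\ell$, where $\ell\ge0$. In this section and the next, the finite complexes that we map out of need not be localized.

By a \emph{functor} we mean a continuous functor from finite dimensional real inner product spaces $U$ and linear isometric embeddings to spaces. We regard a space as a constant functor, and we work in the $\infty$-category of functors. Thus limits and colimits are objectwise homotopy limits and colimits, and $\Map_\ast$ denotes the derived space of pointed natural transformations. If $D$ takes values in spectra, $\Map(A,D)$ denotes the mapping spectrum out of the pointed functor $A$. This $\infty$-category is an $\infty$-topos, so it has internal mapping objects, and fibrations with prescribed fibres have classifying objects \cite[Section 6.1.6]{L}. Obstruction theory takes its usual form. Given a pointed fibration with fibre $\Theta$ and a cell of the base attached along $S^{i-1}\wedge C$, the obstruction to extending a pointed section over the cell lies in $\pi_{i-1}\Map_\ast(C,\Theta)$. The obstruction to extending a vertical homotopy lies in $\pi_i\Map_\ast(C,\Theta)$.

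Write $S^{rU}$ for the one-point compactification of $\R^r\otimes U$, and define
\[
C_j(U)=S^{2ajU},\qquad \bS(U)=(S^{2N-1}\wedge S^{cU})_{(p)} .
\]
Then $C_i\wedge C_j=C_{i+j}$ and $C_j(0)=S^0$. Let $I(U)$ be the unit sphere of $\R^{2a}\otimes U$ with a disjoint basepoint, and put $\overline Z=Z\wedge I$ for any pointed functor $Z$. There is a cofibration
\begin{equation}\label{cofib}
\overline Z\longrightarrow Z\longrightarrow Z\wedge C_1 .
\end{equation}

Since $c$ is even, each $\bS(U)$ is an odd dimensional sphere. By \cite{Go} and \cite[Theorem 3.13]{AM}, $\bS$ is therefore the limit of a tower of principal fibrations with fibres $\Omega^\infty D_\ell$ for $\ell\ge0$, where
\[
D_\ell(U)=(\partial_q\wedge\bS(U)^{\wedge q})_{h\Sigma_q}.
\]
Here $\partial_q$ is a $\Sigma_q$-spectrum which is nonequivariantly a wedge of spheres of dimension $1-q$ \cite{J}. In particular, $D_0=\Sigma^\infty\bS$.

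\begin{lemma}\label{layers}
In degrees $i\le2Nq$, the groups $\pi_iD_\ell(0)$ vanish except when $i=2Nq-2\ell-1$. That group is $\Z_{(p)}$ if $\ell=0$ and $\Zp$ if $\ell\ge1$.
\end{lemma}

\begin{proof}
For $\ell=0$ this holds because $p$ is odd. Let $\ell\ge1$. By \cite[Theorems 3.16 and 3.17]{AM} (see also \cite[Section 1.2]{Ne}), $H^\ast D_\ell(0)$ is the $(2N-1-2\ell)$-fold suspension of the subquotient of the Steenrod algebra $\mathcal A$ spanned by the admissible monomials $\beta^{\epsilon_1}\mathcal P^{i_1}\cdots\beta^{\epsilon_\ell}\mathcal P^{i_\ell}$ with $i_\ell\ge N$. Moreover, it is free over the subalgebra generated by $\beta$ and the $\mathcal P^{p^i}$ with $i\le\ell-2$. Its Poincar\'e series is
\[
x^{b}\prod_{i=0}^{\ell-1}(1+x^{2p^i-1})\Big/\prod_{i=1}^{\ell}(1-x^{2p^i-2}),\qquad b=2Nq-2\ell-1 .
\]
In degrees below $m=2(p-1)p^{\ell-1}$, the subalgebra is all of $\mathcal A$, and the series divided by $x^b$ is that of $\mathcal A$. So the bottom class $D_\ell(0)\to\Sigma^bH\Zp$ is a cohomology isomorphism below degree $b+m$, and hence an isomorphism on $\pi_i$ for $i\le b+m-2$. This suffices if $m\ge2\ell+3$, which fails only for $p=3$ and $\ell=1$. In that case $\mathcal P^1\mathcal P^N=(N+1)\mathcal P^{N+1}\ne0$ because $p$ divides $N$. The map is then a cohomology isomorphism in degree $b+4$ as well, so we may replace $m=4$ by $5$.
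\end{proof}

The next lemma is the reason for introducing $U$. It says that a natural map out of $C_j$ cannot see the low layers of $\bS$, while on the other layers naturality imposes no condition in the range of interest.

\begin{lemma}\label{weights}
Let $1\le j\le a$ and $\epsilon\in\{0,1\}$, and put $w=j+\epsilon d$ and $C=C_j\wedge S^{\epsilon cU}$.
\begin{enumerate}
\item If $w>dq$, then $\Map(C,D_\ell)$ is contractible.
\item If $w\le dq$, then the cofibre of the evaluation map $\Map(C,D_\ell)\to D_\ell(0)$ is $(2Nq+5)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The Weiss derivatives $D^{(i)}$ of a functor $D=D^{(0)}$ satisfy $D^{(i)}(0)=\Map(S^{iU},D)$ and fit in fibre sequences
\[
D^{(i+1)}(V)\longrightarrow D^{(i)}(V)\longrightarrow\Sigma^{-i}D^{(i)}(V\oplus\R),
\]
where for $V=0$ the first map is restriction along $S^{iU}\subset S^{(i+1)U}$ \cite[Proposition 2.2]{W}. If $D(U)=(\Xi\wedge S^{sU})_{hO(s)}$ for an $O(s)$-spectrum $\Xi$, then $D^{(i)}$ is contractible for $i>s$ \cite[Example 5.7]{W}. (These results are stated for spaces; apply them to $\Omega^\infty$ of all suspensions of $D$.) Inducing along $\Sigma_q\to O(cq)$ shows that $D=D_\ell$ has this form with $s=cq$. Also $C=S^{rU}$ with $r=2aj+\epsilon c$.

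If $w>dq$, then $d(q-\epsilon)<j\le a$. Hence
\[
r-s=2aj-2(a+1)d(q-\epsilon)\ge2a-2d(q-\epsilon)>0,
\]
which proves (a).

If $w\le dq$, then $s-r\ge2d(q-\epsilon)$. The spectrum $D(V)$ has no homotopy below degree $m+s\dim V$, where $m=(2N-2)q+1$. By induction using the fibre sequences, the same is true of $D^{(i)}(V)$ for $i\le s$. So the cofibre of $D^{(i+1)}(0)\to D^{(i)}(0)$ has no homotopy below degree $m+s-i$, and the cofibre of $D^{(r)}(0)\to D(0)$ has none below degree
\[
m+s-r+1\ge2Nq-2q+2+2d(q-\epsilon).
\]
This is at least $2Nq+6$, since $d\ge3$, and $q\ge3$ when $\epsilon=1$.
\end{proof}

For $\lambda\in\{1,p^2\}$, let $G_\lambda$ be the internal object of unpointed self-maps of $\bS$. We give it the basepoint $[\lambda]$ induced by the degree $\lambda$ map on $S^{2N-1}$. Define
\[
g_i(j)=\pi_i\Map_\ast(C_j,G_\lambda),\qquad\bar g_i(j)=\pi_i\Map_\ast(\overline C_j,G_\lambda).
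\]

\begin{proposition}\label{obstructions}
Let $1\le j\le2t$. For either value of $\lambda$, the following hold.
\begin{enumerate}
\item If $j<d$, then $g_{2nj-1}(j)=0$. Evaluation at $U=0$ and at the basepoint of $\bS$ gives an isomorphism $g_{2N-1}(d)\cong\pi_{2N-1}(\bS(0))=\Z_{(p)}$.
\item If $j>d$, then $g_{2nj-1}(j)=0$ unless $nj=Nq-\ell$ for some $\ell\ge1$, and $g_{2nj-2}(j)=0$ unless $nj=Nq-N-\ell+1$ for some $\ell\ge1$. No $j$ satisfies both conditions, and both groups have order at most $p$.
\item We have $\bar g_{2nj}(j)=0$ for all $j$, $\bar g_{2nj-1}(j)=0$ for $j\ne d$, and $\bar g_{2nj-2}(j)=0$ for $j>d(p-1)$. The restriction $g_{2N-1}(d)\to\bar g_{2N-1}(d)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\bS$ is a suspension and is $p$-local, evaluation at its basepoint gives a fibre sequence
\begin{equation}\label{evaluation}
\Omega^{2N-1}\Map_\ast(C\wedge S^{cU},\bS)\longrightarrow\Map_\ast(C,G_\lambda)\longrightarrow\Map_\ast(C,\bS)
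\end{equation}
for any pointed functor $C$. Take $C=C_j$ and filter the base and fibre by the tower of $\bS$. By Lemmas \ref{layers} and \ref{weights}, the connectivities of the layers tend to infinity, and in degrees at most $2nj$ the $\ell^{th}$ layer contributes only the following:
\begin{itemize}
\item to the base, if $j\le dq$, one cyclic group in the odd degree $2Nq-2\ell-1$;
\item to the fibre, if $j+d\le dq$, one cyclic group in the even degree $2Nq-2N-2\ell$.
\end{itemize}
These groups have order $p$, apart from the copy of $\Z_{(p)}$ which $\ell=0$ contributes to the base. For $\ell\ge1$ they lie in degree $2nj-1$ or $2nj-2$ exactly under the conditions listed in (b). The values of $nj$ which occur,
\[
Np-N<Np-1<Np^2-N-1<Np^2-2<\cdots,
\]
are distinct and greater than $N$. This proves (a) and (b).

Now take $C=\overline C_j$. By \eqref{cofib}, $\Map(\overline C_j\wedge S^{\epsilon cU},D_\ell)$ is the cofibre of
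\[
\Map(C_{j+1}\wedge S^{\epsilon cU},D_\ell)\longrightarrow\Map(C_j\wedge S^{\epsilon cU},D_\ell),
\]
and this map commutes with evaluation at $U=0$. Let $w=j+\epsilon d$. By Lemma \ref{weights}, the cofibre is contractible if $w>dq$ and is $(2Nq+4)$-connected if $w<dq$. If $w=dq$, it agrees with the target. So in degrees at most $2nj$, the $\ell^{th}$ layer contributes to the base of \eqref{evaluation} only when $j=dq$, in degree $2nj-2\ell-1$. It contributes to the fibre only when $j=d(q-1)$, in degree $2nj-2\ell$. In degrees $2nj-2$, $2nj-1$ and $2nj$, this leaves just $\Z_{(p)}$ for $j=d$ and $\Zp$ for $j=d(p-1)$, which proves (c).
\end{proof}

A \emph{weighted complex} is a pointed functor $Z$ with a filtration $\ast=Z_0\subset Z_1\subset\cdots\subset Z_{2t}=Z$ in which $Z_j$ is obtained from $Z_{j-1}$ by attaching finitely many cones on $S^{2nj-1}\wedge C_j$. We call these the cells of \emph{weight} $j$. Then $Z(0)$ is a complex with only even dimensional cells, and $\overline Z$ is built in the same way from the $S^{2nj-1}\wedge\overline C_j$.

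An \emph{$\bS$-fibration} over a pointed functor $Z$ is a map $R\to Z$ whose fibres at each $U$ are equivalent to $\bS(U)$, together with an identification of the fibre over the basepoint with $\bS$. These are classified by pointed maps to a functor $B$, and $\Omega B\subset G_1$ is the subobject of equivalences. The \emph{Euler class} $e(R)\in H^{2N}(Z(0);\Z_{(p)})$ is that of the spherical fibration $R(0)$. A \emph{map of degree $p^2$} between $\bS$-fibrations is a map over $Z$ which is $[p^2]$ over the basepoint. Such maps are the pointed sections of a fibration over $Z$ with fibre $G_{p^2}$.

\begin{lemma}\label{lowweight}
Let $Z$ be a weighted complex. Every class in $H^{2N}(Z_d(0);\Z_{(p)})$ is the Euler class of an $\bS$-fibration over $Z_d$. If $R$ and $R'$ are $\bS$-fibrations over $Z_d$ with $e(R')=p^2e(R)$, then there is a map $R\to R'$ of degree $p^2$.
\end{lemma}

\begin{proof}
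By Proposition \ref{obstructions}(a), every $\bS$-fibration over $Z_{d-1}$ is trivial. So every $\bS$-fibration over $Z_d$ is pulled back from $Z_d/Z_{d-1}$, which is a wedge of copies of $S^{2N}\wedge C_d$. Over each copy it is determined by a clutching function in $g_{2N-1}(d)\cong\Z_{(p)}$, and up to a universal sign this is its Euler number. Given clutching functions $\chi$ and $\chi'$, a map of degree $p^2$ exists if $[p^2]\circ\chi$ and $\chi'\circ[p^2]$ agree in $\pi_{2N-1}\Map_\ast(C_d,G_{p^2})\cong\Z_{(p)}$. These two elements are $p^2\chi$ and $\chi'$.
\end{proof}

\begin{lemma}\label{primary}
Let $Z$ be a weighted complex and let $z\in H^{2N}(Z(0);\Z_{(p)})$ satisfy $z^{p-1}\equiv0\pmod p$. Then $z$ is the Euler class of an $\bS$-fibration over $Z_{d(p-1)}$.
\end{lemma}

\begin{proof}
Let $L=\Omega^\infty\Sigma D_0$, and let $V$ be the fibre of the stabilization map $\bS\to\Omega L$. The tower of $V$ has layers $D_\ell$ for $\ell\ge1$. By Lemma \ref{weights}, $z$ is realized by a map $Z_d\to Z_d/Z_{d-1}\to L$, and this map extends over $Z$. Let $E\to Z$ be the principal $\Omega L$-fibration it induces. It suffices to find, over $Z_{d(p-1)}$, an $\bS$-fibration $R$ and a map $R\to E$ which on each fibre is an isomorphism on the lowest reduced homology group.

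Such pairs are classified by lifts through a fibration $\Phi\to\widetilde B\to L$, where $\Omega\Phi$ is the object of self-maps of $\bS$ over $\Omega L$. (All such self-maps are equivalences.) These are the sections of $\bS\times_{\Omega L}\bS\to\bS$, a fibration over a suspension with fibre $V$ and a preferred section. Evaluation at the basepoint therefore gives a fibre sequence
\[
\Omega^{2N-1}\Map_\ast(C_j\wedge S^{cU},V)\longrightarrow\Map_\ast(C_j,\Omega\Phi)\longrightarrow\Map_\ast(C_j,V).
\]
The calculation made for \eqref{evaluation}, with the layer $\ell=0$ omitted, shows that $\pi_{2nj-1}\Map_\ast(C_j,\Phi)$ vanishes for $j<d(p-1)$. For $j=d(p-1)$ it shows that this group is a quotient of
\[
\pi_{2Np-3}\Map_\ast(C_j\wedge S^{cU},V)\cong\pi_{2Np-3}V(0)\cong\Zp .
\]
So a lift exists on the cells of weight less than $d(p-1)$, and we must identify the last obstruction.

Carrying out the same construction with ordinary spaces gives a fibration $\Phi_0\to\widetilde B_0\to L(0)$. Since $V(0)$ is $(2Np-4)$-connected, the first nonzero homotopy group of $\Phi_0$ is $\pi_{2N(p-1)-1}(\Phi_0)\cong\pi_{2Np-3}V(0)$. Thus evaluation at $U=0$ is injective on our obstruction group. It carries our obstruction to a cocycle representing the primary obstruction to lifting $Z(0)\to L(0)$ to $\widetilde B_0$. That class is pulled back from $H^{2N(p-1)}(\Omega^\infty\Sigma^\infty S^{2N})$, which is spanned by the $(p-1)^{st}$ power of the fundamental class. It is therefore a multiple of $z^{p-1}$, and so it is zero. As $Z(0)$ has no odd dimensional cells, the cocycle itself is zero.
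\end{proof}

Finally, let $\mathcal B$ classify maps $R\to R'$ of fibrations with fibres $\bS$ over a common base, with basepoint $[p^2]:\bS\to\bS$. Let $\Theta$ be the fibre of the map $\mathcal B\to B$ which remembers only $R'$. Remembering $R$ gives a fibre sequence $G_{p^2}\to\Theta\to B$, whose connecting map $\Omega B\to G_{p^2}$ is composition with $[p^2]$, up to inversion.

\begin{corollary}\label{Theta}
The group $\pi_{2nj-1}\Map_\ast(C_j,\Theta)$ has order at most $p$ for $d<j\le2t$, and $\pi_{2nj}\Map_\ast(\overline C_j,\Theta)=0$ for $1\le j\le 2t$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{obstructions}(b) and (c) to the long exact sequence of this fibre sequence. For $j=d$, note that the connecting map on $\bar g_{2N-1}(d)\cong\Z_{(p)}$ is multiplication by $\pm p^2$, which is injective.
\end{proof}

Over $\Theta$ there is a universal map $R\to\Theta\times\bS$. The homotopy preimage of $\Theta\times\ast$ is a fibration over $\Theta$ whose fibre is the fibre $\bS\{p^2\}$ of $[p^2]$. We denote its connecting map by
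\[
\delta:\Omega\Theta\longrightarrow\bS\{p^2\}.
\]
The composite of $\delta$ with $\bS\{p^2\}\to\bS$ is the connecting map of $R$.

\section{Lifts of Hopf invariants to $S^{2np^k-1}\{p^2\}$}

In this section we prove Proposition \ref{lifts}. We first need natural models for the skeleta of $\Omega S^{2n+1}$ and $F$. Let $Y=S^{2n}\wedge C_1$, and let $Y'\supset Y$ be the smash product of $C_1$ with the reduced mapping cylinder of the degree $p$ map on $S^{2n}$. Let $\bJ_j$ be the $j^{th}$ stage of the James construction on $Y$. Let $\bF_j$ consist of the words of length at most $j$ in the James construction on $Y'$ all of whose letters after the first lie in $Y$. Put $\bJ=\bJ_t$ and $\bF=\bF_t$. By \cite{Gcone}, the inclusion $\partial:\bJ\to\bF$ at $U=0$ is a model for the restriction of $\partial:\Omega S^{2n+1}\to F$ to $2nt$-skeleta.

The functor $\bJ_j$ is obtained from $\bJ_{j-1}$ by attaching $Y^j$ along the fat wedge. In turn, $Y^j$ is obtained from the fat wedge by attaching a cone on the $j$-fold join of $S^{2n-1}\wedge C_1$, which is $S^{2nj-1}\wedge C_j$. So $\bJ$ and $\bJ\wedge\bJ$ are weighted complexes. For $\bF$ we need a natural version of the fact, observed in \cite{GT}, that the attaching maps of $F$ are divisible by $p$. Let $M_j=P^{2nj}(p)\wedge C_j$ and $M_j'=S^{2nj-1}\wedge C_j\subset M_j$. Call a map of pairs a \emph{relative equivalence} if the square it defines is a homotopy pushout.

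\begin{lemma}\label{Moore}
For $2\le j\le t$ there is a relative equivalence $(M_j,M_j')\to(\bF_j,\bF_{j-1})$. Consequently $\bF$ and $\bF\wedge\bF$ are weighted complexes in which the attaching map of each cell of weight at least $3$ is divisible by $p$.
\end{lemma}

\begin{proof}
Since $p$ is odd, the smash product of $P^{2ni}(p)$ and $P^{2nj}(p)$ has $P^{2n(i+j)}(p)$ as a wedge summand carrying the top cell, for $i+j\ge3$ \cite{Nmem}. This gives relative equivalences
\begin{equation}\label{smash}
(M_{i+j},M'_{i+j})\longrightarrow(M_i,M_i')\wedge(M_j,M_j').
\end{equation}
We also have $(Y,\ast)\wedge(M_j,M_j')=(M_{j+1},M'_{j+1})$.

Suppose given a relative equivalence $(A,A')\to(\bF_j,\bF_{j-1})$, where $(A,A')$ is $(Y,\ast)$ if $j=1$ and $(M_j,M_j')$ if $j\ge2$. The pinch map $(M_1,M_1')\to(Y,\ast)$ is a relative equivalence, and so is right multiplication
\[
(\bF_j\times Y,\ \bF_{j-1}\times Y\cup\bF_j\times\ast)\longrightarrow(\bF_{j+1},\bF_j).
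\]
Combining these gives a relative equivalence $(A\times M_1,\ A'\times M_1\cup A\times M_1')\to(\bF_{j+1},\bF_j)$. Its restriction to $\ast\times M_1$ is the pinch map followed by the degree $p$ map into $\bF_1$, which is nullhomotopic. We may therefore collapse $\ast\times M_1$. As $(A,A')$ is the suspension of a pair, the quotient pair splits as the wedge of $(A,A)$ and $(A,A')\wedge(M_1,M_1')$. Restricting to the second summand, and applying \eqref{smash} if $j\ge2$, completes the induction.

Thus the cell of weight $j\ge2$ in $\bF$ is attached by the degree $p$ map on $M_j'$ followed by $M_j'\to\bF_{j-1}$. Smashing the relative equivalences together and using \eqref{smash} again gives the statement for $\bF\wedge\bF$.
\end{proof}

Let $d'=p^{k-1}$ and $d''=d-d'$. The binomial coefficient $\binom{d}{d'}$ is divisible by $p$ exactly once, so $\mu=p/\binom{d}{d'}$ is a unit in $\Z_{(p)}$. Consider the classes
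\[
z'=\mu\,e_{d'}\otimes e_{d''}\in H^{2N}((\bF\wedge\bF)(0);\Z_{(p)}),\qquad
z=\mu\,\gamma_{d'}\otimes\gamma_{d''}\in H^{2N}((\bJ\wedge\bJ)(0);\Z_{(p)}).
\]
Writing $\Delta$ for reduced diagonals, we have
\begin{equation}\label{classes}
\Delta^\ast z'=p^2e_d,\qquad(\partial\wedge\partial)^\ast z'=p^2z,\qquad z^{p-1}\equiv0\pmod p .
\end{equation}
The first equation follows from \eqref{cup}. The last holds because $p-1\ge2$ and $\gamma_{d''}^2=\binom{2d''}{d''}\gamma_{2d''}$ is divisible by $p$.

By Lemma \ref{lowweight}, $z'$ is the Euler class of an $\bS$-fibration over $(\bF\wedge\bF)_d$. For $j>d$, the group $\pi_{2nj-1}\Map_\ast(C_j,B)$ is annihilated by $p$, by Proposition \ref{obstructions}(b). So by Lemma \ref{Moore} the fibration extends to an $\bS$-fibration $R'$ over $\bF\wedge\bF$. Let
\[
\Theta\longrightarrow\mathcal E\longrightarrow\bF\wedge\bF
\]
be the pullback of $\mathcal B\to B$ along the classifying map of $R'$. A lift of a pointed map $f:Z\to\bF\wedge\bF$ to $\mathcal E$ amounts to an $\bS$-fibration $R$ over $Z$ and a map $R\to f^\ast R'$ of degree $p^2$.

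\begin{lemma}\label{s}
The reduced diagonal $\Delta:\bF\to\bF\wedge\bF$ has a lift $s:\bF\to\mathcal E$ whose fibration $R$ has Euler class $e_d$.
\end{lemma}

\begin{proof}
Such a lift exists on $\bF_d$ by Lemma \ref{lowweight} and \eqref{classes}. Suppose it has been extended over $\bF_{j-1}$, where $j>d$. Since $M_j$ is a suspension, the composite $M_j\to\bF\xrightarrow{\Delta}\bF\wedge\bF$ is nullhomotopic, so $\mathcal E$ pulls back to the trivial fibration over $M_j$. The given lift then restricts on $M_j'$ to an element of $\pi_{2nj-1}\Map_\ast(C_j,\Theta)$. This element is annihilated by $p$ by Corollary \ref{Theta}, so it extends over $M_j$. By Lemma \ref{Moore}, the lift extends over $\bF_j$.
\end{proof}

\begin{lemma}\label{sprime}
The composite $\overline{\bJ\wedge\bJ}\to\bJ\wedge\bJ\xrightarrow{\partial\wedge\partial}\bF\wedge\bF$ has a lift $s'$ to $\mathcal E$, and the square
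\[
\xymatrix{
\overline{\bJ}\ar[r]\ar[d]_{\Delta\wedge I} & \bJ\ar[r]^{\partial} & \bF\ar[d]^{s}\\
\overline{\bJ\wedge\bJ}\ar[rr]^{s'} & & \mathcal E
}
\]
commutes up to a pointed homotopy over $\bF\wedge\bF$.
\end{lemma}

\begin{proof}
By Lemma \ref{primary} and \eqref{classes}, there is an $\bS$-fibration over $(\bJ\wedge\bJ)_{d(p-1)}$ with Euler class $z$. By Lemma \ref{lowweight}, its restriction to $(\bJ\wedge\bJ)_d$ has a map of degree $p^2$ to $(\partial\wedge\partial)^\ast R'$. Pull these back to the corresponding stages of $\overline{\bJ\wedge\bJ}$. The obstructions to extending the fibration lie in the groups $\bar g_{2nj-2}(j)$ with $j>d(p-1)$. The obstructions to then extending the map lie in the groups $\bar g_{2nj-1}(j)$ with $j>d$. All of these vanish by Proposition \ref{obstructions}(c), so $s'$ exists.

The two composites around the square lift the same map to $\bF\wedge\bF$. The obstructions to a vertical homotopy between them lie in the groups $\pi_{2nj}\Map_\ast(\overline C_j,\Theta)$, which vanish by Corollary \ref{Theta}.
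\end{proof}

Lemma \ref{sprime} says nothing directly about $U=0$, since $I(0)$ is a point. The next lemma will let us remove the factor $I$ after looping. Let $K$ be the $t^{th}$ stage of the filtration of the little squares model for $\Omega^2\Sigma^2(S^{2n-1}\wedge C_1)$. May's map to the loop space of the little intervals model \cite[Proposition 5.4]{M} is natural and preserves filtrations, as does the equivalence of the latter model with the James construction. We thus have a map
\[
\kappa:\Sigma K\longrightarrow\bJ .
\]
The connectivity of the resulting map $K(0)\to\Omega\bJ(0)\to\Omega^2S^{2n+1}$ tends to infinity with $t$ \cite[Theorem 6.1]{M}.

\begin{lemma}\label{descent}
Every pointed map $K\wedge C_1\to\bS\{p^2\}$ is nullhomotopic.
\end{lemma}

\begin{proof}
By induction on the filtration of $K$, it suffices to show that $\Map_\ast(A,\bS)$ is simply-connected for each of the filtration quotients
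\[
A=\big(\mathrm{Conf}_j(\R^2)_+\wedge_{\Sigma_j}(S^{2n-1}\wedge C_1)^{\wedge j}\big)\wedge C_1,\qquad1\le j\le t .
\]
For this it is enough that $\pi_0$ and $\pi_1$ of $\Map(A,D_\ell)$ vanish for all $\ell$. The configuration space is equivalent to a finite free $\Sigma_j$-complex of dimension $j-1$, so $A$ is built from cells $S^i\wedge C_{j+1}$ with $i\le2nj-1$. If $j\ge dq$, then $\Map(A,D_\ell)$ is contractible by Lemma \ref{weights}(a). If $j<dq$, then applying Lemma \ref{weights}(b) to each cell shows that
\[
\Map(A,D_\ell)\longrightarrow\Map(A(0),D_\ell(0))
\]
is an isomorphism on $\pi_0$ and $\pi_1$.

By \cite{C}, $\widetilde H_\ast(A(0))$ is the weight $j$ part of
\[
H_\ast(\Omega^2S^{2n+1})\cong\Lambda(x_0,x_1,\dots)\otimes\Zp[y_1,y_2,\dots],
\]
where $x_i$ and $y_i$ have weight $p^i$ and degrees $2np^i-1$ and $2np^i-2$. A monomial of weight $j$ has at least $\alpha(j)$ factors, where $\alpha(j)$ is the sum of the base $p$ digits of $j$. So its degree is at most $2nj-\alpha(j)$. This is an increasing function of $j$, and $j\le p^{k+\ell}-1$. The homology of $A(0)$ therefore vanishes above degree
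\[
2n(p^{k+\ell}-1)-(k+\ell)(p-1)\le2Nq-2\ell-4 .
\]
Since $D_\ell(0)$ is $p$-local and $(2Nq-2\ell-2)$-connected, the required groups vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifts}]
Fix a nullhomotopy of $\Delta:S^1\to S^1\wedge S^1$. It induces a nullhomotopy $h_A$ of the reduced diagonal of $\Sigma A$ which is natural in the pointed functor $A$. Given $\varphi:\Sigma A\to\bF$, the map $s\circ\varphi$ lies over $\Delta\circ\varphi=(\varphi\wedge\varphi)\circ\Delta$. Together with the nullhomotopy $(\varphi\wedge\varphi)\circ h_A$, it therefore determines a map $\Sigma A\to\Theta$, naturally in $(A,\varphi)$. Taking $\varphi$ to be the evaluation map $\Sigma\Omega\bF\to\bF$ and adjointing, we obtain
\[
\rho^{(t)}:\Omega\bF\longrightarrow\Omega\Theta\xrightarrow{\ \delta\ }\bS\{p^2\}.
\]
The composite of $\rho^{(t)}$ with $\bS\{p^2\}\to\bS$ is the connecting map of the fibration $R$ of Lemma \ref{s}. At $U=0$ it therefore pulls a generator of $H^{2N-1}(S^{2N-1})$ back to the suspension of the Euler class $e_d$.

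We claim that the composite
\[
f:K\longrightarrow\Omega\bJ\xrightarrow{\Omega\partial}\Omega\bF\xrightarrow{\rho^{(t)}}\bS\{p^2\}
\]
is nullhomotopic. By naturality, $f$ is obtained by adjointing and applying $\delta$ to the map $\theta:\Sigma K\to\Theta$ determined by $s\circ\partial\circ\kappa$ and $(\partial\kappa\wedge\partial\kappa)\circ h_K$. By Lemma \ref{sprime}, the restriction of $s\circ\partial\circ\kappa$ to $\Sigma\overline K$ is homotopic over $\bF\wedge\bF$ to
\[
s'\circ\big(((\kappa\wedge\kappa)\circ\Delta)\wedge I\big).
\]
Replacing $\Delta$ by $h_K$ in this formula gives a nullhomotopy in $\mathcal E$ which covers the given nullhomotopy in $\bF\wedge\bF$. Hence $\theta$ is nullhomotopic on $\Sigma\overline K$, and so $f$ is nullhomotopic on $\overline K$. By \eqref{cofib}, $f$ factors through $K\wedge C_1$, and the claim follows from Lemma \ref{descent}.

It remains to evaluate at $U=0$ and let $t$ grow. Choose CW models of $\Omega F$ and $\Omega^2S^{2n+1}$ with finite skeleta for which $\Omega\partial$ is cellular. For $m\ge2N$, let $\mathcal S_m$ be the set of homotopy classes of maps from the $m$-skeleton of $\Omega F$ to $S^{2N-1}\{p^2\}$ which satisfy (a) and which are nullhomotopic on the $m$-skeleton of $\Omega^2S^{2n+1}$. The connectivities of $\Omega\bF(0)\to\Omega F$ and $K(0)\to\Omega^2S^{2n+1}$ tend to infinity with $t$, so $\rho^{(t)}(0)$ gives an element of $\mathcal S_m$ when $t$ is large. Each $\mathcal S_m$ is finite, because $S^{2N-1}\{p^2\}$ has finite homotopy groups. The inverse limit of the $\mathcal S_m$ is therefore nonempty, and any element of it is represented by a map $\rho_k:\Omega F\to S^{2N-1}\{p^2\}$ satisfying (a). The composite $\rho_k\circ\Omega\partial$ is nullhomotopic on every skeleton. The relevant $\lim^1$ term is that of a tower of finite groups and so vanishes. Hence $\rho_k\circ\Omega\partial$ is nullhomotopic.
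\end{proof}

\begin{remark}
The hypothesis that $p$ is odd is essential to this argument. It enters in Lemma \ref{layers}, in the splitting \eqref{smash}, in the congruence $z^{p-1}\equiv0$, and in the final inequality in the proof of Lemma \ref{descent}. We make no claim about mod-$2$ Moore spaces.
\end{remark}

\end{document}
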